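\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{definition}{Definition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\theoremstyle{definition}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\Hp}{\mathbf H}
\newcommand{\Pb}{\mathbb P}
\newcommand{\Eb}{\mathbb E}
\newcommand{\Ai}{\mathcal A}
\newcommand{\Ci}{\mathcal C}
\newcommand{\Ti}{\mathcal T}
\newcommand{\Li}{\mathcal L}
\newcommand{\SL}{\mathrm{SL}_2(\R)}
\newcommand{\eps}{\varepsilon}
\newcommand{\om}{\omega}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\im}{Im}

\title{Absolute continuity of typical Furstenberg measures\\ and of other stationary measures on the line}
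\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A stationary measure on the line is expected to be absolutely continuous, for almost every parameter, as soon as its entropy exceeds its Lyapunov exponent. For non-linear maps, results of this kind have relied on a transversality condition which is available only in part of the parameter space. We remove this condition. For almost every finite tuple of matrices in $\SL$, chosen with entropy $h$ and having Lyapunov exponent $\gamma$, we prove that the Furstenberg measure has dimension $\min\{1,h/2\gamma\}$ and is absolutely continuous when $h>2\gamma$. The corresponding statement holds in every non-degenerate analytic family of iterated function systems, and at almost every energy of the Anderson--Bernoulli model. It follows that Lyons' random continued fraction has a density for almost every parameter below his threshold, and that at every small coupling the Anderson--Bernoulli density of states has an absolutely continuous part equivalent to Lebesgue measure on the spectrum.
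\end{abstract}

\noindent\textbf{AMS subject classifications:} 28A80, 37H15, 60B20, 82B44.

\noindent\textbf{Keywords:} absolute continuity, Anderson--Bernoulli model, Furstenberg measure, Hausdorff dimension, iterated function system, multiplicity.

\section{Introduction}

Stationary measures of random compositions of maps go back to the Bernoulli convolutions studied by Erd\H os \cite{Erdos} and to the work of Furstenberg \cite{Furstenberg} on products of random matrices. Given finitely many maps $f_a$ of the line and a probability vector $(p_a)$, such a measure solves $\nu=\sum_a p_a\,f_a\nu$. Its dimension is at most $h/\chi$, where $h$ is the entropy of $(p_a)$ and $\chi$ is the mean rate of contraction. Thus $\nu$ is singular when $h<\chi$. Singular examples also exist when $h>\chi$, but they are believed to be exceptional: if the maps depend non-trivially on a parameter $s$, then $\nu$ should have a density for almost every $s$ in this supercritical region.

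Let $X(s,\om)$ be the point coded by a sequence of symbols $\om$. The classical approach to the problem starts from the transversality assumption
\begin{equation}\tag{$\mathcal T_0$}\label{eq:T}
 |X(s,\om)-X(s,\om')|+|\partial_sX(s,\om)-\partial_sX(s,\om')|\ge c>0\quad\text{whenever }\om_1\ne\om'_1 .
\end{equation}
This method is due to Pollicott and Simon \cite{PS95}. It led to the theorem of Solomyak \cite{Solomyak} on Bernoulli convolutions, and was developed by Peres and Schlag \cite{PeresSchlag} and, for non-linear maps, by Simon, Solomyak and Urba\'nski \cite{SSU}. Unfortunately, \eqref{eq:T} tends to fail when the overlaps are large. For similarities, Shmerkin \cite{Shmerkin}, Saglietti, Shmerkin and Solomyak \cite{SSS} and K\"aenm\"aki and Orponen \cite{KO} have bypassed it in several families. They combine the dimension theory of Hochman \cite{Hochman} with a decomposition of $\nu$ into convolutions, which non-linear maps do not provide.

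Less is known in the non-linear case. The dimension has been computed under an exponential separation condition, by Hochman and Solomyak \cite{HS} for Furstenberg measures and by Rapaport \cite{Rapaport} for analytic contractions. Solomyak and Takahashi \cite{ST} have verified this condition for almost every tuple of \emph{positive} matrices. As for absolute continuity, Kaimanovich and Le Prince \cite{KLP} conjectured that it never occurs for finitely many matrices. Counterexamples were found by B\'ar\'any, Pollicott and Simon \cite{BPS} using transversality, and by Bourgain \cite{Bourgain12a} and Kittle \cite{Kittle} using matrices with algebraic entries. To our knowledge, it has remained open whether a typical supercritical Furstenberg measure is absolutely continuous, and even whether it has full dimension.

We answer both questions. For almost every tuple in $\SL$, and for almost every parameter of a non-degenerate analytic iterated function system, we show that
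\begin{equation}\label{eq:main}
 \nu\text{ has exact dimension }\min\{1,h/\chi\},\qquad\text{and}\qquad h>\chi\ \Longrightarrow\ \nu\ll\Li,
\end{equation}
where $\Li$ is Lebesgue measure.

Our argument has a parallel in the study of multifractional Brownian motion by Balan\c ca \cite{Balanca}. That process is analysed through a field which is smooth in the Hurst parameter, and two observations are made. First, the derivatives in the parameter are as regular as the field itself, since differentiating only produces logarithms. Second, the local behaviour can be read from a Taylor expansion in the parameter and from its \emph{multiplicity}, the first order at which the expansion does not vanish. Both observations have analogues for the field $X(s,\om)$ and for the collisions $X(s,\om)=X(s,\om')$. The first one, combined with the entropy formula of Ledrappier \cite{Ledrappier} and Feng and Hu \cite{FengHu}, will show that the multiplicity of these collisions is either one or infinite for almost every $s$. Multiplicity one then replaces \eqref{eq:T}.

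Section~\ref{sec:der} constructs the derivatives of the coding map. The dichotomy for the multiplicity is proved in Section~\ref{sec:mult} (Theorems~\ref{th:dicho} and~\ref{th:sep}). Section~\ref{sec:ifs} treats iterated function systems (Theorem~\ref{th:ifs}). Section~\ref{sec:mat} treats random matrices and the Anderson--Bernoulli model (Theorems~\ref{th:mono}, \ref{th:typical} and~\ref{th:anderson}), where the coding map is not even continuous in the parameter. Three deterministic lemmas are collected in Section~\ref{sec:app}, and examples accompany the main statements.

\section{Derivatives of the coding map}\label{sec:der}

Let $\Ai$ be a finite set with at least two elements, let $(p_a)_{a\in\Ai}$ be a probability vector with positive entries, and put $h=-\sum_ap_a\log p_a$. We equip $\Omega=\Ai^{\mathbf N}$ with the product measure $\Pb$ and the shift $\sigma$. The word $\om_1\cdots\om_n$ is written $\om|n$, and $[w]$ is the cylinder defined by a word $w$. The parameter ranges over a bounded open interval $I$, and ``almost every $(s,\om)$'' refers to $\mu=\Li\otimes\Pb$.

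Let $M$ be either a compact interval, or the projective line $\R\cup\{\infty\}$ with its angular metric. For $a\in\Ai$ and $s\in I$, let $f_{a,s}:M\to M$ be an injective $C^1$ map with non-vanishing derivative, depending continuously on $s$. We write $f_{w,s}=f_{w_1,s}\circ\dots\circ f_{w_n,s}$. A \emph{coding map} is a Borel function $X:I\times\Omega\to M\cap\R$ such that
\begin{equation}\label{eq:code}
 X(s,\om)=f_{\om_1,s}\bigl(X(s,\sigma\om)\bigr)\quad\text{for almost every }(s,\om).
\end{equation}
The law $\nu_s$ of $X(s,\cdot)$ is then stationary. Its Lyapunov exponent is
\[
 \chi(s)=-\Eb\log\bigl|f'_{\om_1,s}(X(s,\sigma\om))\bigr|,
\]
where derivatives are measured in the metric of $M$. We always assume that $\chi(s)>0$ for almost every $s$.

No continuity in $s$ is required of $X$. We ask instead for holomorphic approximations on discs $D(s,\rho)\subset\C$ which shrink slowly.

\begin{definition}\label{def:adm}
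The coding map is \emph{admissible} if there are functions $g_w$, indexed by finite words, meromorphic on a common complex neighbourhood of $I$ and real on the real axis, such that almost every $(s,\om)$ has the following properties.
\begin{itemize}
\item $g_{\om|n}(s)\to X(s,\om)$ as $n\to\infty$.
\item For every $\eps>0$ and all large $n$, the functions $g_{\om|n}$ and $g_{\om|n+1}$ are holomorphic on $D(s,e^{-\eps n})$, and $|g_{\om|n+1}-g_{\om|n}|\le e^{-(\chi(s)-\eps)n}$ on this disc.
\end{itemize}
\end{definition}

Our first statement says that differentiating in the parameter does not change the exponential rate at which the first symbols determine the field. It plays the role of \cite[Proposition 3.1]{Balanca}.

\begin{proposition}\label{prop:der}
Suppose $X$ is admissible. For almost every $(s,\om)$, all the limits $X_k(s,\om)=\lim_n g^{(k)}_{\om|n}(s)$ exist, and for every $k\ge0$ and $\eps>0$,
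\begin{equation}\label{eq:rate}
 \bigl|X_k(s,\om)-g^{(k)}_{\om|n}(s)\bigr|\le e^{-(\chi(s)-\eps)n}\quad\text{for all large }n .
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $\eps<\chi(s)$. Apply Definition~\ref{def:adm} with $\eps'=\eps/(k+2)$. Cauchy's inequality bounds the $k$-th derivative of $g_{\om|n+1}-g_{\om|n}$ at $s$ by $k!\,e^{-(\chi(s)-(k+1)\eps')n}$. Summing this geometric series gives the result.
\end{proof}

In particular $X_0=X$. Outside a set of small measure, the $X_k$ are genuine derivatives.

\begin{proposition}\label{prop:lusin}
Suppose $X$ is admissible, and let $k\ge0$ and $\delta>0$. There exist a Borel set $K\subset I\times\Omega$ with $\mu(K^c)<\delta$, a constant $A$ and a Borel function $Y:\R\times\Omega\to\R$, of class $C^k$ in its first variable, such that for all $j\le k$,
\[
 |\partial_s^jY|\le A\ \text{ on }\R\times\Omega,\qquad \partial_s^jY=X_j\ \text{ on }K .
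\]
\end{proposition}
\begin{proof}
Choose $\eps>0$ such that $\chi(s)\ge(k+2)\eps$ outside a set of measure less than $\delta/3$. For a word $w$ of length $n+1$, let $F_w$ be the set of $s\in I$ for which $g_w$ and $g_{w|n}$ are holomorphic on $D(s,e^{-\eps n})$ and differ there by at most $e^{-(k+1)\eps n}$. By admissibility, there is $n_0$ such that, outside a set of $\mu$-measure less than $2\delta/3$, we have $s\in F_{\om|n+1}$ for all $n\ge n_0$.

For $w$ of length $n+1>n_0$, mollifying an indicator function gives a smooth $\varphi_w$ which equals $1$ near $F_w$, is supported within distance $e^{-\eps n}/2$ of $F_w$, and satisfies $|\varphi_w^{(j)}|\le C_je^{j\eps n}$. Put $u_w=\varphi_w\cdot(g_w-g_{w|n})$. By Cauchy's inequality and the Leibniz rule, the derivatives of $u_w$ of order at most $k$ are bounded by $Ce^{-\eps n}$.

For $w$ of length $n_0$, choose a compact set $F'_w\subset I$ containing no pole of $g_w$, with $\Li(I\setminus F'_w)<\delta/3$. Let $u_w$ be a smooth compactly supported function equal to $g_w$ near $F'_w$. Finally, set
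\[
 Y(s,\om)=\sum_{n\ge n_0}u_{\om|n}(s),\qquad
 K=\bigl\{(s,\om):s\in F'_{\om|n_0}\text{ and }s\in F_{\om|n+1}\text{ for all }n\ge n_0\bigr\}.
\]
The series converges in $C^k$, uniformly in $\om$. At a point of $K$, the $j$-th derivatives of its partial sums are the numbers $g^{(j)}_{\om|n}(s)$. Removing a null set from $K$ ends the proof.
\end{proof}

\section{Multiplicity and absolute continuity}\label{sec:mult}

Throughout this section, $X$ is admissible. For a fixed $s$, a random variable on $\Omega$ is said to be \emph{determined by $X_0$} if it is almost surely equal to a Borel function of $X_0(s,\cdot)$. By analogy with \cite{Balanca}, we define the \emph{multiplicity}
\[
 m_s=\inf\bigl\{k\ge1: X_k(s,\cdot)\text{ is not determined by }X_0\bigr\}\in\{1,2,\dots,\infty\}.
\]
If two sequences are drawn independently from the same fibre of $X_0(s,\cdot)$, then $m_s$ is the first order at which their Taylor coefficients differ with positive probability. Disintegrating $\mu$ along $(s,X_0)$ shows that $s\mapsto m_s$ is measurable.

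Let $V_k=(X_0,\dots,X_k)$. We measure collisions of order $k$ by
\[
 \Ci_k(s,\om,r)=\Pb\bigl\{\om':|V_k(s,\om')-V_k(s,\om)|\le r\bigr\},
\]
so that $\Ci_0(s,\om,r)=\nu_s(B(X(s,\om),r))$. Let $h_*(s)$ be the conditional entropy of $\om_1$ given $X_0(s,\cdot)$, and put
\[
 \alpha(s)=\frac{h-h_*(s)}{\chi(s)} .
\]

For $k=0$, the next proposition is the known dimension formula \cite{Ledrappier,FengHu,HS}, and its proof follows the scheme of Ledrappier and Young \cite{LY}. What matters here is that the exponent is the same for all $k<m_s$.

\begin{proposition}\label{prop:dim}
For almost every $s$, the measure $\nu_s$ is either absolutely continuous or singular, and for every $0\le k<m_s$,
\[
 \lim_{r\to0}\frac{\log\Ci_k(s,\om,r)}{\log r}=\alpha(s)\quad\text{almost surely.}
\]
\end{proposition}
\begin{proof}
Fix $s$ such that \eqref{eq:code} and \eqref{eq:rate} hold almost surely, and omit it from the notation. Write $x_i=X(\sigma^i\om)$.

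If $\nu$ charges a Lebesgue null Borel set, saturate this set under images and preimages by the maps $f_a$. The resulting set $Z$ is still null, and the event $\{X\in Z\}$ is shift invariant. By ergodicity $\nu(Z)=1$, which proves the first assertion.

We next bound $\Ci_0$ from above. The measure $\nu^a=p_a\,f_a\nu$ has density $\pi_a(x)=\Pb(\om_1=a\mid X=x)$ with respect to $\nu$. Let
\[
 \Psi_\rho(\om)=\sup_J\log\frac{\nu(J)}{\nu^{\om_1}(J)},
\]
where $J$ runs over the relatively open intervals of $M$ which contain $X(\om)$ and have length at most $\rho$. By Lemma~\ref{lem:max}, $\Eb\Psi_\rho\to h_*$ as $\rho\to0$. Fix $\eps>0$, and take $\rho$ so small that each $\log|f_a'|$ varies by at most $\eps$ on the preimage under $f_a$ of any interval of length $\rho$.

Let $J_0$ be the open ball of $M$ with centre $x_0$ and radius $e^{-(\chi+3\eps)n}$, and let $J_i=f_{\om_i}^{-1}(J_{i-1})$, an interval containing $x_i$. As long as $|J_{i-1}|\le\rho$,
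\[
 |J_i|\le e^{\eps}\,|f'_{\om_i}(x_i)|^{-1}|J_{i-1}|,\qquad
 \nu(J_{i-1})\le e^{\Psi_\rho(\sigma^{i-1}\om)}\,p_{\om_i}\,\nu(J_i).
\]
Birkhoff's theorem gives $\prod_{l\le i}|f'_{\om_l}(x_l)|^{-1}\le C(\om)e^{(\chi+\eps)i}$ for all $i$. By induction, $|J_i|\le\rho$ for all $i\le n$ when $n$ is large. Multiplying the second inequalities and using Birkhoff's theorem again, we get $\nu(J_0)\le\exp(-n(h-\Eb\Psi_\rho)+o(n))$. The metric of $M$ is equivalent to the Euclidean one near $x_0$. Letting $\rho\to0$ and $\eps\to0$, we obtain
\begin{equation}\label{eq:lowdim}
 \liminf_{r\to0}\frac{\log\Ci_0(\om,r)}{\log r}\ge\alpha .
\end{equation}

Now let $k<m_s$. Since $\Ci_k\le\Ci_0$, it remains to bound $\Ci_k$ from below. Let $P_n(\om)$ be the conditional probability of the cylinder $[\om|n]$ given $X$. The maps $f_w$ are injective and the symbols are independent, so $P_n=\prod_{i\le n}\pi_{\om_i}(x_{i-1})$. Therefore, almost surely,
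\[
 P_n=e^{-nh_*+o(n)},\qquad \Pb([\om|n])=e^{-nh+o(n)} .
\]
Fix $\eps\in(0,\chi)$, let $r_n=2(k+1)e^{-(\chi-\eps)n}$, and for $w\in\Ai^n$ put
\[
 \beta_w(\om)=\frac{\Pb\{\om'\in[w]:|V_k(\om')-V_k(\om)|\le r_n\}}{\Ci_k(\om,r_n)} .
\]
The probability vector $(\beta_w)$ is a function of $V_k(\om)$, hence is determined by $X_0$. Conditioning on $X_0$ gives $\Eb[\beta_{\om|n}/P_n]\le1$. By the Borel--Cantelli lemma, $\beta_{\om|n}\le n^2P_n$ for all large $n$.

Let $G_l$ be the event that \eqref{eq:rate} holds, at all orders up to $k$, for every $n\ge l$. Almost every $\om$ lies in some $G_l$, and by martingale convergence $\Pb(G_l\cap[\om|n])\ge\frac12\Pb([\om|n])$ for large $n$. Every $\om'\in G_l\cap[\om|n]$ then satisfies $|V_k(\om')-V_k(\om)|\le r_n$. Consequently,
\[
 \Ci_k(\om,r_n)\ge\frac{\Pb([\om|n])}{2n^2P_n}=e^{-n(h-h_*)+o(n)} .
\]
Letting $\eps\to0$ gives $\limsup_{r\to0}\log\Ci_k(\om,r)/\log r\le\alpha$, which together with \eqref{eq:lowdim} concludes the proof.
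\end{proof}

We can now show that intermediate multiplicities occur only on a null set of parameters.

\begin{theorem}\label{th:dicho}
For almost every $s\in I$, either $m_s=\infty$, or $m_s=1$ and $\nu_s$ is absolutely continuous.
\end{theorem}
\begin{proof}
Suppose the contrary. Then there are $k\ge0$ and a set $\Lambda\subset I$ of positive measure on which $m_s=k+1$ and Proposition~\ref{prop:dim} applies. If $k=0$, we may also assume that $\nu_s$ is singular for all $s\in\Lambda$.

\emph{Step 1: a fixed proportion of the collisions of order $k$ are transverse.}
Let $\Pb_{s,\om}$ be the conditional law of $\om'$ given $X_0(s,\om')=X_0(s,\om)$. For $s\in\Lambda$, the variable $X_{k+1}(s,\cdot)$ is not determined by $X_0$. Hence there is $\eta\in(0,1)$ such that
\[
 \Pb_{s,\om}\bigl\{\om':|X_{k+1}(s,\om')-X_{k+1}(s,\om)|>\eta\bigr\}>2\eta
\]
on a subset of $\Lambda\times\Omega$ of measure larger than $\eta$. Take $K$, $A$ and $Y$ from Proposition~\ref{prop:lusin}, at order $k+2$ and with $\delta=\eta^2/4$. Write $K_s=\{\om:(s,\om)\in K\}$. Since $\int\Pb_{s,\om}(K_s^c)\,d\mu=\mu(K^c)$, Markov's inequality gives a set $G\subset K\cap(\Lambda\times\Omega)$ of positive measure on which
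\begin{equation}\label{eq:fibre}
 \Pb_{s,\om}\bigl\{\om'\in K_s:|X_{k+1}(s,\om')-X_{k+1}(s,\om)|>\eta\bigr\}>\eta .
\end{equation}
Define
\[
 \Ti(s,\om,r)=\Pb\bigl\{\om'\in K_s:\ |V_k(s,\om')-V_k(s,\om)|\le r,\ |X_{k+1}(s,\om')-X_{k+1}(s,\om)|>\eta\bigr\}.
\]
For $s\in\Lambda$, the variables $V_k$ and $X_0$ generate the same $\sigma$-field up to null sets, so $\Pb_{s,\om}$ is also the conditional law given $V_k$. For a closed interval $L$ with rational endpoints, let $B_L=\{\om'\in K_s:X_{k+1}(s,\om')\notin L\}$. By Lemma~\ref{lem:diff}, for almost every $\om$ and all such $L$,
\[
 \frac{\Pb\{\om'\in B_L:|V_k(s,\om')-V_k(s,\om)|\le r\}}{\Ci_k(s,\om,r)}\longrightarrow\Pb_{s,\om}(B_L)\quad\text{as }r\to0 .
\]
On $G$, by \eqref{eq:fibre}, we can choose $L$ containing the closed $\eta$-neighbourhood of $X_{k+1}(s,\om)$ and such that $\Pb_{s,\om}(B_L)>\eta$. Thus, almost everywhere on $G$,
\begin{equation}\label{eq:prop}
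 \Ti(s,\om,r)\ge\eta\,\Ci_k(s,\om,r)\quad\text{for all small }r .
\end{equation}

\emph{Step 2: transverse collisions are short.}
For two sequences $\om,\om'$, put $\Delta=Y(\cdot,\om')-Y(\cdot,\om)$ and
\[
 E_r(\om,\om')=\bigl\{s:\ |\Delta^{(j)}(s)|\le r\text{ for all }j\le k,\ \ |\Delta^{(k+1)}(s)|>\eta\bigr\}.
\]
For $(s,\om)\in K$, we have $\Ti(s,\om,r)\le\Pb\{\om':s\in E_r(\om,\om')\}$. Let $J$ be an interval of length at most $\eta/(4A)$ which meets $E_r(\om,\om')$. Since $|\Delta^{(k+2)}|\le2A$, we have $|\Delta^{(k+1)}|\ge\eta/2$ throughout $J$. Hence $\Delta^{(k)}$ is monotone on $J$, and
\begin{equation}\label{eq:short}
 \Li\bigl(J\cap E_r(\om,\om')\bigr)\le4r/\eta .
\end{equation}

\emph{Step 3: the case $k=0$.}
Covering $I$ by finitely many such intervals, we get $\int_K\Ti\,d\mu\le Cr$. By Fatou's lemma, $\liminf_{r\to0}\Ti/r<\infty$ almost everywhere on $K$. By \eqref{eq:prop},
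\[
 \liminf_{r\to0}\,r^{-1}\nu_s\bigl(B(X(s,\om),r)\bigr)<\infty\quad\text{almost everywhere on }G .
\]
This contradicts the singularity of $\nu_s$, by Lemma~\ref{lem:diff}.

\emph{Step 4: the case $k\ge1$.}
Let $r$ be small, let $J$ be an interval of length $r^{2/3}$, and fix $\om$. Denote by $\Omega_J$ the set of $\om'$ such that $J\cap E_r(\om,\om')$ has positive measure. For $\om'\in\Omega_J$, both $\Delta$ and $\Delta'$ are at most $r$ in absolute value at some point of $J$. This is where $k\ge1$ is used. Taylor's formula gives
\[
 \sup_J|\Delta|\le r+r^{5/3}+Ar^{4/3}\le2r .
\]
Thus, if $\tilde\nu_s$ denotes the law of $Y(s,\cdot)$,
\[
 \Pb(\Omega_J)\le\tilde\nu_s\bigl(B(Y(s,\om),2r)\bigr)\quad\text{for \emph{every} }s\in J .
\]
On the other hand, \eqref{eq:short} and Fubini's theorem give
\[
 \int_J\mathbf 1_K(s,\om)\,\Ti(s,\om,r)\,ds\le\frac{4r}{\eta}\,\Pb(\Omega_J).
\]
We combine these two inequalities, sum over $O(r^{-2/3})$ intervals covering $I$, and integrate in $\om$. With the convention $0/0=0$,
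\[
 \int_K\frac{\Ti(s,\om,r)}{\tilde\nu_s(B(X(s,\om),2r))}\,d\mu\le Cr^{1/3}.
\]
By the Borel--Cantelli lemma, at almost every point of $K$ the integrand is at most $r^{1/4}$ for all small $r\in2^{-\mathbf N}$. By Lemma~\ref{lem:diff}, the ratio $\tilde\nu_s(B(x,2r))/\nu_s(B(x,2r))$ stays bounded as $r\to0$, for $\nu_s$-almost every $x$. Using \eqref{eq:prop}, we find that almost everywhere on $G$,
\[
 \Ci_k(s,\om,r)\le C(s,\om)\,r^{1/4}\,\Ci_0(s,\om,2r)\quad\text{for all small }r\in2^{-\mathbf N}.
\]
Since $k<m_s$, Proposition~\ref{prop:dim} turns this into $\alpha(s)\ge\alpha(s)+\frac14$, a contradiction.
\end{proof}

Step 3 is a form of a known principle of Alberti \cite{Alberti}: a planar measure which decomposes along two transverse families of curves is absolutely continuous. See De Philippis and Rindler \cite[Corollary 1.12]{DPR} for the general statement. The new ingredient is Step 4, which excludes tangencies of any finite order without a uniform bound on that order.

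It remains to rule out infinite multiplicity in the supercritical region. A qualitative assumption is enough.

\begin{theorem}\label{th:sep}
Suppose that, for almost every $s$, the map $\om\mapsto(X_k(s,\om))_{k\ge0}$ is injective on a set of probability one. Then $\nu_s$ satisfies \eqref{eq:main} for almost every $s$.
\end{theorem}
\begin{proof}
By Proposition~\ref{prop:dim}, $\nu_s$ has exact dimension $\alpha(s)$, so $\alpha(s)\le1$. If $\nu_s$ is absolutely continuous, then $\alpha(s)=1$. In that case $h\ge\chi(s)$ and \eqref{eq:main} holds.

Otherwise, for almost every $s$, Theorem~\ref{th:dicho} gives $m_s=\infty$. The map $X_0(s,\cdot)$ is then injective on a Borel set of probability one. Hence $h_*(s)=0$ and $\alpha(s)=h/\chi(s)\le1$, so \eqref{eq:main} holds again.
\end{proof}

\section{Analytic iterated function systems}\label{sec:ifs}

Let $U\subset\R^q$ be open and connected, and let $M$ be a compact interval. We consider real analytic maps $(s,x)\mapsto f_{a,s}(x)$ from $U\times M$ to $M$, with $f'_{a,s}\ne0$. To allow neutral fixed points, we express contraction as follows.

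\begin{itemize}
\item[(A)] Every point of $U$ has a neighbourhood $D\subset\C^q$ for which there is a compact convex set $Q$, with $M\subset Q\subset\C$, such that the maps extend holomorphically to a neighbourhood of $\overline D\times Q$, satisfy $f_{a,z}(Q)\subset Q$ for $z\in D$, and
\[
 \sup_{z\in D}\ \max_{w\in\Ai^n}\ \diam f_{w,z}(Q)\longrightarrow0\quad\text{as }n\to\infty .
\]
\end{itemize}
Condition (A) holds whenever $|f'_{a,s}|<1$ on $U\times M$: take for $Q$ a small closed neighbourhood of $M$, and then $D$ small enough. Under (A), the limit $X(s,\om)=\lim_nf_{\om|n,s}(x_*)$ does not depend on $x_*\in M$ and is real analytic in $s$. Following Hochman \cite{Hochman}, we call the family \emph{non-degenerate} if the functions $X(\cdot,\om)$ and $X(\cdot,\om')$ are distinct whenever $\om\ne\om'$.

\begin{theorem}\label{th:ifs}
Consider a non-degenerate family satisfying {\rm(A)}, with $\chi>0$ on $U$. Then $\nu_s$ satisfies \eqref{eq:main} for Lebesgue almost every $s\in U$.
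\end{theorem}
\begin{proof}
Assume first that $q=1$, and work on an interval $I\subset D$. We check admissibility with $g_w(z)=f_{w,z}(x_*)$. Fix $s\in I$ and $\eps>0$. There is $\kappa>0$ such that $|f'_{a,z}(y)|\le e^\eps|f'_{a,s}(x)|$ whenever $x\in M$, $y\in Q$, $|y-x|\le\kappa$ and $|z-s|\le\kappa$.

The functions $X(\cdot,\om)$ are holomorphic and uniformly bounded on $D$, hence equicontinuous at $s$. The set $f_{\om_{i+1}\cdots\om_n,z}(Q)$ contains $X(z,\sigma^i\om)$. By (A), there are therefore $n_0$ and $\rho\in(0,\kappa)$ such that this set lies within distance $\kappa$ of $X(s,\sigma^i\om)$ whenever $n-i\ge n_0$ and $|z-s|\le\rho$. The chain rule, the convexity of $Q$ and Birkhoff's theorem give, for almost every $\om$ and all large $n$,
\[
 \sup_{|z-s|\le\rho}\diam f_{\om|n,z}(Q)\le Ce^{\eps n}\prod_{i\le n-n_0}\bigl|f'_{\om_i,s}(X(s,\sigma^i\om))\bigr|\le e^{-(\chi(s)-2\eps)n}.
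\]
Both $g_{\om|n}(z)$ and $g_{\om|n+1}(z)$ belong to $f_{\om|n,z}(Q)$, so $X$ is admissible. Moreover $X_k=\partial_s^kX$.

For general $q$, apply Theorem~\ref{th:dicho} along the segments parallel to a vector $v\in\mathbf Q^q\setminus\{0\}$, and use Fubini's theorem. For almost every $s$ such that $\nu_s$ is not absolutely continuous, all the derivatives $\partial_v^kX(s,\cdot)$, with $v$ rational and $k\ge1$, are determined by $X_0$. Hence there is a set of probability one on which $X(s,\om)=X(s,\om')$ forces the Taylor series of $X(\cdot,\om)-X(\cdot,\om')$ at $s$ to vanish. By analyticity and non-degeneracy, $X(s,\cdot)$ is injective on this set. We conclude as in Theorem~\ref{th:sep}.
\end{proof}

\begin{example}
For the maps $x\mapsto sx\pm1$, with $0<s<1$, distinct sequences give distinct power series. Theorem~\ref{th:ifs} thus contains the theorem of Solomyak \cite{Solomyak}, with a proof that uses no estimate on the zeros of these series. It applies equally to every non-degenerate analytic curve of self-similar systems on the line, whether or not the contraction ratios are equal.
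\end{example}

\begin{example}
Lyons \cite{Lyons} studied the random continued fraction generated, with equal probabilities, by
\[
 f_{0,s}(x)=\frac{x}{1+x},\qquad f_{1,s}(x)=\frac{x+s}{1+x+s},\qquad x\in[0,1],\ s>0 .
\]
The exponent $\chi(s)$ is increasing and crosses $\log2$ at $s_c\in(0.2688,0.2689)$. Lyons proved that $\nu_s$ is singular for $s>s_c$, and raised the question of absolute continuity below $s_c$. Simon, Solomyak and Urba\'nski \cite{SSU} obtained it for almost every $s\in(0.215,s_c)$ by transversality.

Let $Q$ be the closed disc with diameter $[0,1]$, that is, the image of the closed right half-plane under $x\mapsto x/(1+x)$. For $\operatorname{Re}z\ge c>0$, both maps send $Q$ into itself and are $1$-Lipschitz on $Q$. The second one contracts by the factor $(1+c)^{-2}$, which gives $\chi>0$. The $l$-th iterate of the first one is $x/(1+lx)$, whose modulus on $Q$ is at most $1/l$. A long word contains either many ones or a long run of zeros, so (A) holds. For $s>1$ the two images of $[0,1]$ are disjoint, so the family is non-degenerate. Therefore \emph{$\nu_s$ is absolutely continuous for almost every $s\in(0,s_c)$}.
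\end{example}

\section{Random products of matrices}\label{sec:mat}

We now let matrices act on $M=\R\cup\{\infty\}$ by M\"obius transformations. A tuple $(A_a)\in\SL^{\Ai}$ is \emph{non-elementary} if the group it generates is not relatively compact and preserves no finite subset of $M$. For such a tuple, we use the following theorems of Furstenberg and Le Page; see \cite[Part A, Chapters II and V]{BL}.
\begin{itemize}
\item There is a unique stationary probability measure $\nu$, the \emph{Furstenberg measure}, and it has no atoms.
\item The Lyapunov exponent $\gamma=\lim_n\frac1n\Eb\log\|A_{\om_1}\cdots A_{\om_n}\|$ is positive, and $\gamma=\sum_ap_a\int\log\|A_a\xi_x\|\,\nu(dx)$, where $\xi_x$ is a unit vector representing $x$.
\item For every unit vector $\xi$ and $\eps>0$, the probability that $\bigl|\log\|A_{\om_1}\cdots A_{\om_n}\xi\|-n\gamma\bigr|>\eps n$ decays exponentially in $n$.
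\end{itemize}
The derivative of $A\in\SL$ at $x$ in the angular metric is $\|A\xi_x\|^{-2}$. Hence $\chi=2\gamma$.

We consider matrices $A_a(z)$ whose entries are real polynomials, with $\det A_a(s)>0$ for real $s$. A hat denotes division by the square root of the determinant. We call the family a \emph{polynomial family} if $(\hat A_a(s))$ is non-elementary for almost every $s\in I$. Let $f_{a,z}$ be the associated M\"obius maps, and put $g_w(z)=f_{w,z}(0)$. Should this rational function be identically infinite, we replace it by $0$; the proof below shows that this does not affect large $n$.

In general the limit point is not analytic in $s$. Nevertheless, its derivatives grow slowly enough along a subsequence.

\begin{proposition}\label{prop:gevrey}
For a polynomial family, the limit $X(s,\om)=\lim_ng_{\om|n}(s)$ exists almost everywhere and is an admissible coding map. Its law is the Furstenberg measure of $(\hat A_a(s))$. Moreover, for almost every $(s,\om)$,
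\begin{equation}\label{eq:gevrey}
 \liminf_{j\to\infty,\ j\ \mathrm{odd}}\ \frac1j\left|\frac{X_j(s,\om)}{j!}\right|^{1/j}<\infty .
\end{equation}
\end{proposition}
\begin{proof}
Put $S_{n,l}=A_{\om_{n+1}}\cdots A_{\om_l}$ and $S_n=S_{0,n}$. Write $b(B)$ and $d(B)$ for the two entries of the column $Be_2$, so that $g_{\om|n}=b(S_n)/d(S_n)$. By the large deviation estimate and the Borel--Cantelli lemma, for almost every $(s,\om)$,
\[
 \|\hat S_n(s)e_2\|=e^{n\gamma+o(n)},\qquad\|\hat S_{n,2n}(s)e_2\|=e^{n\gamma+o(n)},
\]
where $\gamma=\gamma(s)$. The wedge product of $\hat S_ne_2$ and $\hat S_{n+1}e_2$ is bounded, so the angles between consecutive directions are summable. Hence $g_{\om|n}(s)$ converges in $M$, and its limit satisfies \eqref{eq:code}. The law of the limit is stationary, so it is the Furstenberg measure, and the limit is almost surely finite. It follows that $|d(\hat S_n(s))|=e^{n\gamma+o(n)}$.

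A direct computation gives, for $l>n$,
\begin{equation}\label{eq:diffg}
 g_{\om|l}-g_{\om|n}=\frac{\det S_n\cdot b(S_{n,l})}{d(S_n)\,d(S_l)} .
\end{equation}
At the point $s$, the right-hand side equals $b(\hat S_{n,l})/(d(\hat S_n)d(\hat S_l))$. For $l\in\{n+1,2n\}$, its modulus is therefore at most $e^{-2\gamma n+o(n)}$.

Consider the non-zero polynomials appearing in \eqref{eq:diffg} for these two values of $l$. They have $O(n)$ complex zeros in total. Let $\delta_n(s,\om)$ be the minimum of $1$ and the distance from $s$ to these zeros. For every $\om$ and $t\le1$,
\begin{equation}\label{eq:zeros}
 \Li\{s\in I:\delta_n(s,\om)<t\}\le C_0\,nt .
\end{equation}
If $\theta\le1/2$ and $|z-s|\le\theta\delta_n$, factoring shows that each of these polynomials $u$ satisfies $|u(z)/u(s)|\in[(1-\theta)^{\deg u},(1+\theta)^{\deg u}]$. Thus, for $l\in\{n+1,2n\}$ and large $n$, the functions $g_{\om|n}$ and $g_{\om|l}$ have no pole in $D(s,\theta\delta_n)$, and
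\begin{equation}\label{eq:disc}
 \sup_{D(s,\theta\delta_n)}|g_{\om|l}-g_{\om|n}|\le\exp\bigl(-2\gamma n+C_1\theta n+o(n)\bigr).
\end{equation}
By \eqref{eq:zeros}, almost everywhere $\delta_n\ge n^{-3}$ for large $n$. Since $\theta$ is arbitrarily small, the case $l=n+1$ proves admissibility.

We turn to \eqref{eq:gevrey}. For $t\in(0,1)$, let $B_{j,t}$ be the set of $(s,\om)$ such that $\delta_{2^ij}\ge t4^{-i}/j$ for all $i\ge0$. By \eqref{eq:zeros}, $\mu(B_{j,t}^c)\le2C_0t$. Hence almost every $(s,\om)$ belongs, for some $t>0$, to $B_{j,t}$ for infinitely many odd $j$. Fix such a point and such a large $j$, and choose $\theta\le1/2$ with $C_1\theta\le\gamma/2$. We expand
\[
 X_j=g^{(j)}_{\om|j}(s)+\sum_{i\ge0}\bigl(g_{\om|2^{i+1}j}-g_{\om|2^ij}\bigr)^{(j)}(s).
\]
On $D(s,\theta\delta_j)$, the numerator of $g_{\om|j}$ is at most exponential in $j$, and so is the inverse of its denominator. Thus $|g_{\om|j}|\le C^j$ there, with $C$ independent of $j$. Cauchy's inequality and \eqref{eq:disc}, with $l=2n$, now give
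\[
 \frac{|X_j|}{j!}\le\Bigl(\frac{j}{\theta t}\Bigr)^j\Bigl[C^j+\sum_{i\ge0}\bigl(4^ie^{-\gamma2^i}\bigr)^j\Bigr]
 \le\Bigl(\frac{j}{\theta t}\Bigr)^j\Bigl[C+\sum_{i\ge0}4^ie^{-\gamma2^i}\Bigr]^j ,
\]
which proves \eqref{eq:gevrey}.
\end{proof}

The bound \eqref{eq:gevrey} is exactly what Carleman's criterion for the moment problem requires. It will replace analyticity for families which are monotone in the parameter. Let $\Hp$ be the open upper half-plane, and $\overline\Hp$ its closure in the Riemann sphere.

\begin{theorem}\label{th:mono}
Consider a polynomial family with the following two properties.
\begin{itemize}
\item[\rm(M1)] For all but finitely many $z\in\Hp$, the maps $f_{a,z}$ send $\overline\Hp$ into itself.
\item[\rm(M2)] There are $z_0\in\Hp$ and a closed subset $Q\ni0$ of the Riemann sphere such that the matrices $A_a(z_0)$ are invertible, and the sets $f_{a,z_0}(Q)$ are pairwise disjoint subsets of $Q$.
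\end{itemize}
Then, for almost every $s\in I$, the Furstenberg measure $\nu_s$ satisfies \eqref{eq:main} with $\chi=2\gamma(s)$.
\end{theorem}
\begin{proof}
By (M1) and the open mapping theorem, each $g_w$ is either constant or maps $\Hp$ into $\Hp$. By Proposition~\ref{prop:gevrey} and Lemma~\ref{lem:moment}, for almost every $(s,\om)$ the limit of $g_{\om|n}(z_0)$ exists, and depends only on $s$ and on the sequence $(X_k(s,\om))_{k\ge0}$.

This limit belongs to $f_{\om|l,z_0}(Q)$ for every $l$. By (M2), the sets $f_{w,z_0}(Q)$ with $w\in\Ai^l$ are pairwise disjoint. The limit therefore determines $\om$, and Theorem~\ref{th:sep} applies.
\end{proof}

Every typical tuple lies on such a family, which is obtained by composing with rotations.

\begin{theorem}\label{th:typical}
Fix a probability vector $(p_a)_{a\in\Ai}$ with positive entries and entropy $h$. For Haar almost every $(A_a)\in\SL^{\Ai}$, the Furstenberg measure has exact dimension
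\[
 \min\Bigl\{1,\frac{h}{2\gamma}\Bigr\}.
\]
It is absolutely continuous if $h>2\gamma$, and singular if $h<2\gamma$.
\end{theorem}
\begin{proof}
Elementary tuples form a null set. Indeed, an elementary group fixes a point of $\Hp$ or preserves a set of at most two points of $M$. The squares of two generators then share a complex eigenvector, so their commutator has trace $2$. This is a proper algebraic condition.

Given $(B_a)\in\SL^{\Ai}$, put
\[
 A_a(z)=B_aR(z),\qquad R(z)=\begin{pmatrix}1&z\\-z&1\end{pmatrix}.
\]
For real $s$, the matrix $\hat R(s)$ is a rotation. By Fubini's theorem and the invariance of Haar measure, for almost every $(B_a)$ this is a polynomial family on $I=(0,1)$, and the points $B_a(i)\in\Hp$ are distinct.

The Cayley transform $c(x)=(1+ix)/(1-ix)$ maps $\Hp$ onto the unit disc, and $c(R(z)x)=c(z)c(x)$. This gives (M1). It also shows that $R(z)\overline\Hp$ shrinks to the point $i$ as $z\to i$. Hence (M2) holds with $Q=\overline\Hp$ and any $z_0\ne i$ close enough to $i$.

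Let $Z$ be the Borel set of non-elementary tuples for which \eqref{eq:main} fails. By Theorem~\ref{th:mono}, for almost every $(B_a)$, we have $(B_a\hat R(s))\notin Z$ for almost every $s\in I$. Using Fubini's theorem and invariance once more, we find that $Z$ is null. Finally, a measure of dimension less than one is singular.
\end{proof}

\begin{example}
We always have $\gamma\le\max_a\log\|A_a\|$. Consequently, for almost every pair of matrices in $\SL$ with operator norms less than $\sqrt2$, chosen with equal probabilities, the Furstenberg measure is absolutely continuous. The conjecture of \cite{KLP} thus fails almost everywhere in this explicit neighbourhood of the pairs of rotations.
\end{example}

Our last application concerns the operator
\[
 (H_\om u)(n)=u(n+1)+u(n-1)+v_{\om_n}u(n)\quad\text{on }\ell^2(\mathbf Z),
\]
where the real numbers $v_a$ are distinct and the symbols $\om_n$, $n\in\mathbf Z$, are independent with law $(p_a)$. With two values, this is the Anderson--Bernoulli model. Its almost sure spectrum is $\Sigma=\bigcup_a[v_a-2,v_a+2]$. Let $N$ be its integrated density of states and $\gamma(E)$ its Lyapunov exponent. Let $\nu_E$ be the Furstenberg measure of the matrices
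\[
 A_a(E)=\begin{pmatrix}0&1\\-1&v_a-E\end{pmatrix},\qquad f_{a,E}(x)=\frac1{v_a-E-x}.
\]
Up to sign and conjugation, these are the inverses of the transfer matrices, and their Lyapunov exponent is $\gamma(E)$.

\begin{theorem}\label{th:anderson}
For Lebesgue almost every $E\in\R$, the measure $\nu_E$ has exact dimension $\min\{1,h/2\gamma(E)\}$, and is absolutely continuous if $2\gamma(E)<h$. For almost every $E\in\Sigma$ such that $2\gamma(E)<h$, the measure $\nu_E$ is equivalent to Lebesgue measure, and $N'(E)>0$.
\end{theorem}
\begin{proof}
For $a\ne a'$, the map $f_{a,E}^{-1}\circ f_{a',E}$ is a non-trivial translation, whose only finite orbit is $\{\infty\}$. Its conjugate by $f_{a,E}$ has $\{0\}$ as its only finite orbit. The tuple is therefore non-elementary for every $E$.

Condition (M1) is immediate. For (M2), take $z_0=iy$ and $Q=\{|x|\le2/y\}$, where $y\ge2$ and $4/y<\min_{a\ne a'}|v_a-v_{a'}|$. Then $f_{a,z_0}(Q)\subset Q$. An equality $f_{a,z_0}(x)=f_{a',z_0}(x')$ would give $v_a-v_{a'}=x-x'$, which is impossible for $a\ne a'$ and $x,x'\in Q$. Theorem~\ref{th:mono}, applied on each bounded interval, proves the first assertion.

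Now let $E\in(v_a-2,v_a+2)$ be such that $\nu_E$ has a density $\phi$. Apart from countably many energies, $f_{a,E}$ is smoothly conjugate to an irrational rotation. By stationarity, it maps the set $\{\phi>0\}$ into itself up to a null set. Ergodicity of the rotation gives $\phi>0$ almost everywhere.

It remains to bound $N'$ from below. For $z\in\Hp$, the diagonal Green function is
\[
 G(z)=\frac1{v_{\om_0}-z-m^+(z)-m^-(z)} .
\]
Here $m^\pm(z)=\lim_ng_{\om^\pm|n}(z)$ are the Weyl functions of the two half-lines, built on the independent sequences $\om^\pm=(\om_{\pm n})_{n\ge1}$. By Fatou's theorem, $\pi N'(E)=\lim_{y\downarrow0}\Eb\im G(E+iy)$ for almost every $E$.

Write $X_k^\pm=X_k(E,\om^\pm)$. Passing to the limit in \eqref{eq:lip} gives $|m^\pm(E+iy)-X_0^\pm|\le yX_1^\pm$. Since $\im m^\pm\ge0$, we also have $\im G(E+iy)\ge y\,|G(E+iy)|^2$. Hence, for every $L>0$,
\[
 \Eb\im G(E+iy)\ge\frac{p_a}{(2L+2)^2\,y}\ \Pb\bigl(X_1^+\le L,\ X_1^-\le L,\ |v_a-E-X_0^+-X_0^-|\le y\bigr).
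\]
Let $\phi_L$ be the density of the law of $X_0$ restricted to the event $\{X_1\le L\}$. Lebesgue's differentiation theorem and Fatou's lemma yield
\[
 \pi N'(E)\ge\frac{2p_a}{(2L+2)^2}\int_\R\phi_L(x)\,\phi_L(v_a-E-x)\,dx .
\]
As $L\to\infty$, the functions $\phi_L$ increase to $\phi>0$. The integral is therefore positive for large $L$.
\end{proof}

\begin{example}
Take a potential with values $\pm\lambda$ and equal probabilities. The Lyapunov exponent is an infimum of continuous functions of $(\lambda,E)$, so it is upper semi-continuous, and it vanishes on $\{0\}\times[-2,2]$. Hence there is $\lambda_0>0$ such that $2\gamma<\log2$ on the whole spectrum whenever $0<\lambda<\lambda_0$. \emph{For every such $\lambda$, the absolutely continuous part of the density of states is equivalent to Lebesgue measure on $\Sigma$.}

At large coupling, Carmona, Klein and Martinelli \cite{CKM} proved that the density of states has a singular part. At small coupling, Bourgain showed that the H\"older exponent of $N$ in the bulk tends to one \cite{Bourgain12b}, and obtained differentiability there for certain algebraic values of $\lambda$ \cite{Bourgain14}. No arithmetic condition on $\lambda$ is needed above.
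\end{example}

We end this section with the limits of the method. The differentiation theorem used in Theorem~\ref{th:dicho} has no rate. We therefore obtain neither regularity of the densities nor a bound on the dimension of the exceptional parameters, and we decide no individual parameter. For the same reason, Theorem~\ref{th:anderson} does not exclude a singular part of the density of states at small coupling, carried by the exceptional energies. Excluding it would seem to require a quantitative form of \eqref{eq:prop}.

\section{Appendix: three deterministic lemmas}\label{sec:app}

The first lemma is Besicovitch's differentiation theorem; see \cite[Theorem 2.12]{Mattila}.

\begin{lemma}\label{lem:diff}
Let $\nu$ and $\nu'$ be Radon measures on $\R^n$. For $\nu$-almost every $x$, the ratio $\nu'(B(x,r))/\nu(B(x,r))$ has a finite limit as $r\to0$. This limit is the density of the part of $\nu'$ which is absolutely continuous with respect to $\nu$. In particular, if $\nu$ is a singular measure on $\R$, then $\nu(B(x,r))/r\to\infty$ for $\nu$-almost every $x$.
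\end{lemma}

In dimension one, the intervals need not be centred. The following consequence is standard in the dimension theory of invariant measures.

\begin{lemma}\label{lem:max}
Let $\nu$ be a probability measure on $M$, and let $\nu'\le\nu$ be a measure with density $\pi$. For $x$ in the support of $\nu$, put $\psi_\rho(x)=\sup_J\log(\nu(J)/\nu'(J))$, where $J$ runs over the relatively open intervals containing $x$ and of length at most $\rho$. Then
\[
 \lim_{\rho\to0}\int\psi_\rho\,d\nu'=-\int\log\pi\,d\nu' .
\]
\end{lemma}
\begin{proof}
Every finite family of intervals has a subfamily with the same union which covers each point at most twice. The set $\{\psi_\rho>t\}$ is covered by open intervals such that $\nu'(J)<e^{-t}\nu(J)$. Applying the previous remark to its compact subsets gives $\nu'\{\psi_\rho>t\}\le2e^{-t}$. Thus $\psi_\rho$ is $\nu'$-integrable.

The same remark gives the weak type $(1,1)$ inequality for the non-centred maximal operator of $\nu$. By density of continuous functions, $\nu'(J)/\nu(J)\to\pi(x)$ as $J$ shrinks to $x$, for $\nu$-almost every $x$. Hence $\psi_\rho$ decreases to $-\log\pi$, and dominated convergence applies.
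\end{proof}

The last lemma converts \eqref{eq:gevrey} into a uniqueness statement. It rests on Carleman's theorem \cite{Akhiezer}: a finite positive measure on $\R$ with moments $M_l$ is determined by them if $\sum_lM_{2l}^{-1/2l}=\infty$.

\begin{lemma}\label{lem:moment}
Let $s\in\R$. Let $(g_n)$ be real rational functions with no pole at $s$, each of which is constant or maps $\Hp$ into $\Hp$. Then
\begin{equation}\label{eq:lip}
 |g_n(s+iy)-g_n(s)|\le y\,g_n'(s)\quad\text{for all }y>0 .
\end{equation}
Suppose moreover that $g_n^{(j)}(s)/j!\to c_j$ for every $j\ge0$, and that $|c_j|\le(Cj)^j$ for some $C$ and infinitely many odd $j$. Then $g_n$ converges pointwise on $\Hp$, and its limit depends only on $s$ and $(c_j)_{j\ge0}$.
\end{lemma}
\begin{proof}
The real rational function $\zeta\mapsto g_n(s-1/\zeta)-g_n(s)$ vanishes at infinity. It is either zero or maps $\Hp$ into $\Hp$. Therefore
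\[
 g_n(s-1/\zeta)-g_n(s)=\int_\R\frac{\tau_n(dx)}{x-\zeta}
\]
for a finitely supported positive measure $\tau_n$. Expanding at infinity, we see that the $l$-th moment of $\tau_n$ is $(-1)^lg_n^{(l+1)}(s)/(l+1)!$. In particular $\tau_n(\R)=g_n'(s)$, and the choice $\zeta=i/y$ gives \eqref{eq:lip}.

Under the additional assumptions, all the moments of $\tau_n$ converge. The sequence $(\tau_n)$ is thus tight, and every limit point has moments $M_l=(-1)^lc_{l+1}$. If $M_0=0$, the only limit point is zero.

Otherwise, $(M_{2l}/M_0)^{1/2l}$ is non-decreasing in $l$, and it is at most $C'l$ for infinitely many $l$. For each such $l$, the indices between $l/2$ and $l$ contribute at least a fixed positive amount to Carleman's series, which therefore diverges.

In both cases, $\tau_n$ converges weakly to a measure $\tau$ which depends only on $(c_j)$. Hence $g_n(s-1/\zeta)\to c_0+\int(x-\zeta)^{-1}\tau(dx)$ for every $\zeta\in\Hp$.
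\end{proof}

\begin{thebibliography}{99}

\bibitem{Akhiezer} N.~I. Akhiezer. \emph{The classical moment problem and some related questions in analysis}. Oliver and Boyd, Edinburgh, 1965.

\bibitem{Alberti} G.~Alberti. Rank one property for derivatives of functions with bounded variation. \emph{Proc. Roy. Soc. Edinburgh Sect. A}, 123:239--274, 1993.

\bibitem{Balanca} P.~Balan\c ca. Some sample path properties of multifractional Brownian motion. arXiv:1408.0317, 2014.

\bibitem{BPS} B.~B\'ar\'any, M.~Pollicott, and K.~Simon. Stationary measures for projective transformations: the Blackwell and Furstenberg measures. \emph{J. Stat. Phys.}, 148:393--421, 2012.

\bibitem{BL} P.~Bougerol and J.~Lacroix. \emph{Products of random matrices with applications to Schr\"odinger operators}. Birkh\"auser, Boston, 1985.

\bibitem{Bourgain12a} J.~Bourgain. Finitely supported measures on $SL_2(\mathbb R)$ which are absolutely continuous at infinity. In \emph{Geometric aspects of functional analysis}, Lecture Notes in Math. 2050, pages 133--141. Springer, 2012.

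\bibitem{Bourgain12b} J.~Bourgain. On the Furstenberg measure and density of states for the Anderson--Bernoulli model at small disorder. \emph{J. Anal. Math.}, 117:273--295, 2012.

\bibitem{Bourgain14} J.~Bourgain. An application of group expansion to the Anderson--Bernoulli model. \emph{Geom. Funct. Anal.}, 24:49--62, 2014.

\bibitem{CKM} R.~Carmona, A.~Klein, and F.~Martinelli. Anderson localization for Bernoulli and other singular potentials. \emph{Comm. Math. Phys.}, 108:41--66, 1987.

\bibitem{DPR} G.~De Philippis and F.~Rindler. On the structure of $\mathcal A$-free measures and applications. \emph{Ann. of Math.}, 184:1017--1039, 2016.

\bibitem{Erdos} P.~Erd\H os. On a family of symmetric Bernoulli convolutions. \emph{Amer. J. Math.}, 61:974--976, 1939.

\bibitem{FengHu} D.-J. Feng and H.~Hu. Dimension theory of iterated function systems. \emph{Comm. Pure Appl. Math.}, 62:1435--1500, 2009.

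\bibitem{Furstenberg} H.~Furstenberg. Noncommuting random products. \emph{Trans. Amer. Math. Soc.}, 108:377--428, 1963.

\bibitem{Hochman} M.~Hochman. On self-similar sets with overlaps and inverse theorems for entropy. \emph{Ann. of Math.}, 180:773--822, 2014.

\bibitem{HS} M.~Hochman and B.~Solomyak. On the dimension of Furstenberg measure for $SL_2(\mathbb R)$ random matrix products. \emph{Invent. Math.}, 210:815--875, 2017.

\bibitem{KO} A.~K\"aenm\"aki and T.~Orponen. Absolute continuity in families of parametrised non-homogeneous self-similar measures. \emph{J. Fractal Geom.}, 10, 2023.

\bibitem{KLP} V.~A. Kaimanovich and V.~Le Prince. Matrix random products with singular harmonic measure. \emph{Geom. Dedicata}, 150:257--279, 2011.

\bibitem{Kittle} S.~Kittle. Absolutely continuous Furstenberg measures. Preprint, 2023.

\bibitem{Ledrappier} F.~Ledrappier. Une relation entre entropie, dimension et exposant pour certaines marches al\'eatoires. \emph{C. R. Acad. Sci. Paris S\'er. I Math.}, 296:369--372, 1983.

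\bibitem{LY} F.~Ledrappier and L.-S. Young. The metric entropy of diffeomorphisms. II. \emph{Ann. of Math.}, 122:540--574, 1985.

\bibitem{Lyons} R.~Lyons. Singularity of some random continued fractions. \emph{J. Theoret. Probab.}, 13:535--545, 2000.

\bibitem{Mattila} P.~Mattila. \emph{Geometry of sets and measures in Euclidean spaces}. Cambridge University Press, 1995.

\bibitem{PeresSchlag} Y.~Peres and W.~Schlag. Smoothness of projections, Bernoulli convolutions, and the dimension of exceptions. \emph{Duke Math. J.}, 102:193--251, 2000.

\bibitem{PS95} M.~Pollicott and K.~Simon. The Hausdorff dimension of $\lambda$-expansions with deleted digits. \emph{Trans. Amer. Math. Soc.}, 347:967--983, 1995.

\bibitem{Rapaport} A.~Rapaport. Dimension of self-conformal measures associated to an exponentially separated analytic IFS on $\mathbb R$. Preprint, 2024.

\bibitem{SSS} S.~Saglietti, P.~Shmerkin, and B.~Solomyak. Absolute continuity of non-homogeneous self-similar measures. \emph{Adv. Math.}, 335:60--110, 2018.

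\bibitem{Shmerkin} P.~Shmerkin. On the exceptional set for absolute continuity of Bernoulli convolutions. \emph{Geom. Funct. Anal.}, 24:946--958, 2014.

\bibitem{SSU} K.~Simon, B.~Solomyak, and M.~Urba\'nski. Invariant measures for parabolic IFS with overlaps and random continued fractions. \emph{Trans. Amer. Math. Soc.}, 353:5145--5164, 2001.

\bibitem{Solomyak} B.~Solomyak. On the random series $\sum\pm\lambda^n$ (an Erd\H os problem). \emph{Ann. of Math.}, 142:611--625, 1995.

\bibitem{ST} B.~Solomyak and Y.~Takahashi. Diophantine property of matrices and attractors of projective iterated function systems in $\mathbb{RP}^1$. \emph{Int. Math. Res. Not.}, 2021(16):12639--12669, 2021.

\end{thebibliography}

\end{document}
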